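\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\PV}{\mathrm{PV}}
\newcommand{\LB}{\mathrm{LB}}

\newtheorem*{thm}{Theorem}
\newtheorem{clm}{Claim}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newtheorem*{rems}{Remarks}

\begin{document}

\title{A limitation on lower bound proofs in $S^1_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We show unconditionally that Buss's theory $S^1_2$ does not prove that NP is hard on average for co-nondeterministic circuits of subexponential size, not even for infinitely many input lengths. The same construction separates $S^1_2$ from $T^1_2$ if NP is hard on average for polynomial size circuits, and in particular if one-way functions exist.
\end{abstract}

A circuit lower bound can be written as an arithmetical sentence, and one may ask which of the theories $\PV_1 \subseteq S^1_2 \subseteq T^1_2 \subseteq \dots$ of bounded arithmetic prove it (see \cite{Bus86} for the theories and \cite{Oli25} for a survey of the question). A lower bound against nondeterministic circuits leads to a sentence
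\begin{equation}\label{aea}
\forall x\, \exists y\, \forall z \le t(x)\ \varphi(x,y,z)
\end{equation}
with a p-time $\varphi$. Here $x$ is a circuit, $y$ describes an input on which it errs, and $z$ ranges over computations that would show that there is no error. A proof of (\ref{aea}) yields a p-time Student who finds $y$ by proposing candidates to an all-powerful Teacher, who answers every wrong candidate with a counter-example $z$. The number of rounds is constant for proofs in $\PV_1$ \cite{KPT91} and polynomial for proofs in $S^1_2$ \cite{Kra92,Pud92}.

Building on \cite{Kra11,Pic15}, Pich and Santhanam \cite{PS21} used this to show that $\PV_1$ does not prove that an NP language is hard on average for co-nondeterministic circuits of size $2^{n^\delta}$. Extending the result to stronger theories is Open Problem 5.8(d) in \cite{Oli25}, and the next theory in the hierarchy is $S^1_2$. Li and Oliveira \cite{LO23} treat stronger theories at the price of moving the lower bound up the polynomial hierarchy. For NP itself, Je\v{z}il and Tsintsilidas \cite{JT26} reach a subtheory of $S^1_2$ whose Student has polylogarithmically many rounds. For $S^1_2$ there are results for its intuitionistic version \cite{CLO25} and results under a derandomization assumption \cite{CRT25}; a recent account is in \cite[Sec.1.2]{KhPS26}.

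The difficulty is that the known arguments against Student pay for every round. It appears again in the problem of separating $S^1_2$ from $T^1_2$. These theories differ if $\mathrm{P}^{\mathrm{NP}[\log]} \ne \mathrm{P}^{\mathrm{NP}}$ \cite{Kra93} or if PLS problems are hard \cite{BK94}. The hardness of NP alone, however, has given lower bounds only for a sublinear number of rounds \cite{KPS90,JT26}. If the input is a list of hard instances, a Student with polynomially many rounds can ask about all of them.

We start from the idea by which Kraj\'{\i}\v{c}ek \cite{Kra20} refuted KPT interpolation. He lines up hard instances along an induction and lets advice play the role of Teacher, until Student has to deal with an instance on his own. There each round costs half of the line. We make the line much longer than its description, and we arrange that \emph{every} instance on it has a witness. It is then enough to look at the first witness that Student shows without having received it, and the number of rounds no longer enters the estimate.

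The size of a circuit will mean the length of its code, in a usual encoding where substituting constants for inputs does not increase the size. A circuit $C(x,y)$, viewed as nondeterministic, accepts $x$ if $C(x,y)=1$ for some $y$.

\begin{defi}[after \cite{PS21,LO23}]
Let $d \ge 1$ be an integer and let $s(n), h(n) \ge 1$ be functions bounded by $2^{O(n)}$ and computable in that time, with $s$ non-decreasing. The formula $\LB_n(d,s,h)$ says:
\begin{itemize}
\item there is a nondeterministic circuit $C$ on $\bits^n$ of size at most $n^d$, such that
\item for every nondeterministic circuit $D$ on $\bits^n$ of size at most $s(n)$
\item there is a list of $h(n)$ distinct strings $x$ for which $C$ accepts $x$ iff $D$ accepts $x$.
\end{itemize}
The sentence $\LB(d,s,h)$ says that for every $N_0$ there is an $N$ such that $n := ||N||$ satisfies $n \ge ||N_0||$ and $\LB_n(d,s,h)$.
\end{defi}

\noindent
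The strings on the list are the errors that $D$ makes as a circuit for the complement of $C$, so $h=1$ expresses a worst-case lower bound. Since $n$ is the length of the length of $N$, the formula $\LB_n$ is bounded and the theory may work with whole truth tables.

\bigskip

Let $T$ be $S^1_2$ in the language of PV, extended by all true universal sentences and by the dual weak pigeonhole principle dWPHP: no p-time function with parameters maps $\bits^j$ onto $\bits^{j+1}$. For a circuit $R(u,v)$ with $u \in \bits^m$ put $L_R := \{u \mid \exists v\ R(u,v)=1\}$. Call $R$ {\bf $(s,\epsilon)$-hard} if every deterministic circuit $F$ of size at most $s$ satisfies
\[
\Prob_u[\,u \in L_R \wedge R(u,F(u))=0\,] \ \ge\ \epsilon
\]
for uniformly chosen $u$.

\begin{thm}
\hfill
\begin{enumerate}
\item Let $d \ge 1$, and let $0<\delta<1$ and $0<\gamma<\delta^2/(d+1)$ be rational. Then $T$ does not prove
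\[
\LB\big(d,\ 2^{\lfloor n^\delta\rfloor},\ 2^{\,n-\lfloor n^\gamma\rfloor}\big)\ .
\]

\item Assume that for some $\beta>0$ and all large $r$ there is a $(2^{r^\beta},1/r)$-hard circuit of size at most $r$. Then for every $d$ there is a $b$ such that $T$ does not prove even $\LB(d,n^b,1)$.

\item Assume that for every $b$ there are arbitrarily large $r$ with an $(r^b,1/r)$-hard circuit of size at most $r$. Then $T$ does not prove $\Sigma^b_1$-induction. In particular, $S^1_2 \ne T^1_2$.
\end{enumerate}
\end{thm}

\begin{rems}
\hfill
\begin{enumerate}
\item Part 1 has no unproved hypothesis. The lower bounds for NP considered in \cite{PS21,LO23} ask for at least $2^n/n$ errors at all lengths $n \ge n_0$. Each of them implies in $T$ a sentence from part 1, and so none of them is provable in $S^1_2$.

\item By the reduction to the uniform distribution of Impagliazzo and Levin \cite{IL90}, the hypothesis of part 3 holds if some NP search problem is hard on average for polynomial size circuits under some samplable distribution. Thus it holds if there is a one-way function secure against such circuits. Subexponential security gives the hypothesis of part 2. To my knowledge, neither of the assumptions of \cite{Kra93,BK94} has been derived from one-way functions.

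\item The proof relativizes: one may give the same oracle to all circuits and to all function symbols of $T$. With a $\Sigma^p_{i-1}$-complete oracle the theory contains $S^i_2$. Part 1 then concerns $S^i_2$ and the $i$-th level of the polynomial hierarchy, and part 3 gives $S^i_2 \ne T^i_2$ under the relativized hypothesis.

\item Several ingredients are borrowed. Turning a lower bound against its own provability is the plan of \cite{PS21}. Claim~\ref{product} is Yao's amplification argument \cite{Yao82} with a threshold, cf.\ \cite{IJK09}. Storing Teacher's answers in small tables by means of a Nisan--Wigderson design \cite{NW94} comes from \cite{Kra11}, and the conclusion of Claim~\ref{line} is modelled on unforgeable signatures \cite{GMR88}. Unprovability is derived from a computationally sound proof system in \cite{CRT25}, and hard total search problems are derived from the average-case hardness of NP in \cite{HNY17}.
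\end{enumerate}
\end{rems}

\bigskip
\noindent
{\bf Proof of the theorem.}
We use the following form of the witnessing theorem of \cite{Kra92,Pud92}. Suppose that $S^1_2(\alpha)$, in the language of p-time functions with an oracle $\alpha$, proves (\ref{aea}) with $\varphi$ open. Then there is a Student with oracle $\alpha$, running in total time polynomial in $|x|$, who for every $x$ and against every Teacher eventually proposes a $y$ that has no counter-example.

\begin{clm}\label{witness}
If $T$ proves (\ref{aea}) with $\varphi$ open, then some Student with polynomial total time and polynomial advice succeeds against every Teacher. If $z$ does not occur in $\varphi$, then $y$ is computable in polynomial time with polynomial advice.
\end{clm}

\noindent
For each $\kappa$ fix $\kappa+2$ strings of length $\kappa$ with the following property: no circuit of size at most $\kappa$ from $\bits^j$ to $\bits^{j+1}$, $j<\kappa$, has the $(j+1)$-bit prefixes of all of them in its range. Random strings will do, since there are fewer than $2^{\kappa+1}$ circuits and each violates the property with probability at most $2^{-\kappa-2}$. Let the oracle $\alpha$ provide the bits of these strings, with $\kappa$ given in unary.

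It is a true universal sentence that no sequence consists of preimages of all these prefixes. Together with the sharply bounded collection available in $S^1_2(\alpha)$, it implies dWPHP for circuits, and hence for p-time functions. So (\ref{aea}) follows in $S^1_2(\alpha)$ from a single true sentence $\forall w\,\theta(w)$ with $\theta$ open. Apply the witnessing theorem to
\[
\forall x\,\exists y,w\,\forall z \le t(x)\ \big(\varphi(x,y,z) \vee \neg\theta(w)\big)\ .
\]
The second disjunct is always false, and the part of $\alpha$ that Student can reach fits into polynomial advice. If $z$ is absent, Student can check his candidates himself. This proves the claim.

\bigskip

Next we turn a hard circuit into puzzles that almost always have a solution but are almost never solved. Let $r \ge 2$ and $\ell \ge 1$, and let $R(u,v)$ be an $(s,1/r)$-hard circuit of size at most $r$, with $u \in \bits^m$ and $1 \le m \le r$. Put
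\[
\mu := \Prob_u[u \in L_R]\ ,\qquad \eta := 2^{-\ell-2}\ ,\qquad t := 2r^2(\ell+2)\ .
\]
A \emph{puzzle} is a tuple $(u_1,\dots,u_t)$ of $m$-bit strings. A \emph{solution} is a tuple $(v_1,\dots,v_t)$ such that $R(u_i,v_i)=1$ for at least $(\mu-\frac1{2r})t$ indices $i$.

\begin{clm}\label{product}
A random puzzle is unsolvable with probability less than $\eta$. There is an absolute constant $c_0$ such that a circuit $G$ of size $g$, where $(g r 2^\ell)^{c_0} \le s$, solves a random puzzle with probability less than $2\eta$.
\end{clm}

\noindent
Fix a subset of $\bits^m$. By Hoeffding's inequality, the fraction of the $u_i$ lying in it falls short of its density by $\frac1{2r}$ or more with probability at most $\exp(-t/(2r^2))<\eta$. The same bound holds for exceeding the density. Applied to $L_R$ this gives the first statement.

For the second statement, a \emph{trial} for $u$ places $u$ at a random position $i$, fills the other positions at random and runs $G$. It succeeds if the $i$-th output $v_i$ satisfies $R(u,v_i)=1$. Let $p(u)$ be the probability of success and put
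\[
B := \{u \in L_R \mid p(u) < \eta/t\}\ .
\]
For $u \in L_R \setminus B$, the probability that $mt/\eta$ independent trials all fail is at most $\exp(-m)<2^{-m}$. Hence one fixed choice of the trials works for all these $u$. This gives a circuit of size $(gr2^\ell)^{O(1)}$ that finds a witness for every $u \in L_R\setminus B$. For a suitable $c_0$ the hardness of $R$ applies, so $B$ has density at least $1/r$ and $L_R \setminus B$ has density at most $\mu-1/r$.

If $G$ solves a random puzzle, then one of two events occurs. Either $G$ outputs a correct $v_i$ for some $u_i \in B$, which has probability at most $t\,2^{-m}\sum_{u\in B}p(u) \le \eta$. Or at least $(\mu-\frac1{2r})t$ of the $u_i$ lie in $L_R\setminus B$, which has probability less than $\eta$. The claim follows.

\bigskip

Now we pack $2^\ell$ puzzles into one circuit of size polynomial in $r$ and $\ell$. An \emph{$S$-bounded program} is a program of length at most $S$ for a fixed universal machine, stopped after $S$ steps.

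\begin{clm}\label{line}
There is an absolute constant $c$ with the following property. Let $r\ge2$, $\ell\ge1$ and $S \ge r+2^\ell$, and assume that some circuit of size at most $r$ is $(S^c,1/r)$-hard. Let $G_a$, for $a \in \bits^\ell$, be $S$-bounded programs. Then there are a circuit $V(a,\sigma)$ of size at most $(r\ell)^c$ and strings $\sigma_a$ such that for every $a\in\bits^\ell$:
\begin{enumerate}
\item[(i)] $V(a,\sigma_a)=1$;
\item[(ii)] on input $V$ and $(\sigma_{a'})_{a' \ne a}$, the program $G_a$ does not output any $\sigma$ with $V(a,\sigma)=1$.
\end{enumerate}
\end{clm}

\noindent
Form the puzzles from the hard circuit. They have $\lambda := tm$ bits. Take a prime $q$ with $\lambda \le q \le 2\lambda$, and let $p_a$ be the polynomial over $\mathbb{F}_q$ of degree less than $\ell$ whose coefficients are the bits of $a$. A $0/1$ matrix $K$ with $\lambda$ rows and $q$ columns determines the puzzles
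\[
K[a] := \big(K_{i,p_a(i)}\big)_{0 \le i<\lambda}\ ,\qquad a \in \bits^\ell\ .
\]
For $a \ne a'$ the puzzles $K[a]$ and $K[a']$ share fewer than $\ell$ entries of $K$. Let $V(a,\sigma)$ be the circuit, with $K$ built in, that checks whether $\sigma$ is a solution of $K[a]$. It has size $(r\ell)^{O(1)}$, and its code is computed from $K$ by a circuit of size $(r\ell)^{O(1)}$. Let $\sigma_a$ be the lexicographically first solution of $K[a]$, or a string of zeros if there is none.

Choose $K$ uniformly at random and consider one $a$. The puzzle $K[a]$ is uniformly distributed, so (i) fails with probability less than $\eta$.

For (ii), fix arbitrarily all entries of $K$ outside $K[a]$. Each $\sigma_{a'}$ with $a' \ne a$ now depends on fewer than $\ell$ bits of $K[a]$, and can be read from a table with at most $2^\ell$ rows. So the whole input of $G_a$, and therefore also its output, is computed from $K[a]$ by a circuit of size $S^{O(1)}$. If $c$ is large enough, Claim~\ref{product} applies to this circuit. Averaging over the fixed entries, (ii) fails with probability less than $2\eta$.

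The probability that (i) or (ii) fails for some $a$ is thus less than $3\eta\,2^\ell = 3/4$, and a suitable $K$ exists.

\bigskip

We turn to parts 1 and 2. Suppose that $T$ proves $\LB(d,s,h)$. The axioms of $T$ are universal closures of bounded formulas, so by Parikh's theorem \cite{Par71} the quantifier $\exists N$ can be bounded by a term in $N_0$. Hence there is a constant $k$ such that $T$ proves, for all $\nu = ||N_0|| \ge 1$,
\begin{equation}\label{dense}
\exists n\ \big(\nu \le n \le k\nu \ \wedge\ \LB_n(d,s,h)\big)\ .
\end{equation}
As $T$ is sound, (\ref{dense}) is also true for every $\nu \ge 1$. Put $\ell = \ell(\nu) := 2(k\nu)^d+2$.

\begin{clm}\label{easy}
There is a constant $e$ such that whenever $2 \le r \le 2^\ell$ and $(r\ell)^c \le s(\nu)$, no circuit of size at most $r$ is $(2^{e\ell},1/r)$-hard.
\end{clm}

\noindent
A \emph{message} is a pair consisting of a nondeterministic circuit $C$ of size at most $(k\nu)^d$ and an input $x$ of $C$. We identify it with the string $\langle C,x\rangle \in \bits^\ell$ obtained by padding both $C$ and $x$ by $10\dots0$ to length $\ell/2$. The message is \emph{positive} if $C$ accepts $x$. Consider the following statement about $N_0$, a circuit $V(a,\sigma)$ of size at most $s(\nu)$, and a table $(w_a)_{a \in \bits^\ell}$:
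\begin{quote}
$(*)$\quad If every message $a=\langle C,x\rangle$ satisfies $C(x,w_a)=1$ or $V(a,w_a)=1$, then there are a message $a=\langle C,x\rangle$ and strings $y,\sigma$ with $C(x,y)=1$ and $V(a,\sigma)=1$.
\end{quote}

To prove $(*)$ in $T$, take $n$ from (\ref{dense}) and the circuit $C$ provided by $\LB_n$. The circuit
\[
D(x,\sigma) := V(\langle C,x\rangle,\sigma)
\]
arises from $V$ by substituting constants, so its size is at most $s(\nu)\le s(n)$. By $\LB_n$ there is an $x \in \bits^n$ accepted by both $C$ and $D$ or by neither. The entry $w_{\langle C,x\rangle}$ excludes the second case, and the first case is the conclusion of $(*)$.

The hypothesis of $(*)$ can be checked in time polynomial in the length of $N_0$, $V$ and the table. So $(*)$ has the form (\ref{aea}) without $z$. By Claim~\ref{witness}, some p-time algorithm $A$ with polynomial advice finds $(a,y,\sigma)$ whenever the hypothesis holds.

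Fix an $N_0$ with $||N_0||=\nu$, and for each positive message $a'=\langle C,x\rangle$ fix a $y_{a'}$ with $C(x,y_{a'})=1$. For a positive message $a$ define the program $G_a$ as follows. It contains all the $y_{a'}$ and the advice for $A$. It forms the table
\[
w_{a'} := \begin{cases} y_{a'} & \text{if $a'$ is a positive message,}\\ \sigma_{a'} & \text{otherwise,}\end{cases}
\]
runs $A$ on $N_0$, $V$ and this table, and outputs the string $\sigma$ found. The table is the same for all positive $a$, and it does not use $\sigma_a$. For the remaining $a$ let $G_a$ be trivial. For circuits $V$ of size at most $(r\ell)^c \le 2^{2c\ell}$, these programs have length and running time at most $S := 2^{e_0\ell}$, where $e_0 \ge 2$ is a constant independent of $\nu$ and $r$.

Put $e := ce_0$ and suppose that a $(2^{e\ell},1/r)$-hard circuit of size at most $r$ exists. Take $V$ and the strings $\sigma_a$ from Claim~\ref{line}. The size of $V$ is at most $s(\nu)$, and by (i) the table satisfies the hypothesis of $(*)$. So $A$ returns a positive message $a$ and a $\sigma$ with $V(a,\sigma)=1$. This $\sigma$ is the output of $G_a$, contrary to (ii). The claim is proved.

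\bigskip

\noindent
\emph{Part 1.} Here $s(n)=2^{\lfloor n^\delta\rfloor}$ and $h(n)=2^{n-\lfloor n^\gamma\rfloor}$. Let $\nu$ be large and put $m_0 := \lceil \nu^{(d+1)/\delta}\rceil$. Since (\ref{dense}) is true, $\LB_m(d,s,h)$ holds for some $m$ with $m_0 \le m \le km_0$. Let $C$ be the circuit it provides and put $r := 2^{\lceil m^\gamma\rceil}$. The size of $C$ is at most $m^d \le r$.

The circuit $C$ is $(2^{m^\delta/2},1/r)$-hard. Indeed, if $F$ has size at most $2^{m^\delta/2}$, then $D(x) := \neg C(x,F(x))$ has size at most $s(m)$. The strings on which $C$ and $D$ agree are exactly those $x \in L_C$ for which $C(x,F(x))=0$. By $\LB_m$ there are at least $h(m) \ge 2^m/r$ of them.

By the choice of $\gamma$ we have
\[
\log r = O\big(\nu^{\gamma(d+1)/\delta}\big) = o(\nu^\delta)\ ,
\]
so $r \le 2^\ell$ and $(r\ell)^c \le s(\nu)$ for large $\nu$. Moreover $m^\delta/2 \ge \nu^{d+1}/2 \ge e\ell$. This contradicts Claim~\ref{easy}.

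The same proof applies when the circuit $C$ in the definition is replaced by a fixed nondeterministic machine running in time $2^{n^{o(1)}}$. Take $d=1$ and use $x$ alone as the message. At length $m$ the machine is described by a circuit of size $2^{m^{o(1)}} \le r$.

\medskip

\noindent
\emph{Part 2.} Take an integer $b > c\,(d+(d+1)/\beta)$ and suppose that $T$ proves $\LB(d,n^b,1)$. Put $r := \lceil \nu^{(d+1)/\beta}\rceil$. For large $\nu$ we have $r \le 2^\ell$, $(r\ell)^c \le \nu^b$ and $r^\beta \ge \nu^{d+1} \ge e\ell$. So the hypothesis of part 2 contradicts Claim~\ref{easy}.

\medskip

\noindent
\emph{Part 3.} Read $a \in \bits^\ell$ as a number. Induction on $a$ for the $\Sigma^b_1$ formula $\exists\sigma\ V(a,\sigma)=1$ proves that, for every circuit $V$ and every $\sigma_0$ with $V(0,\sigma_0)=1$,
\begin{equation}\label{ind}
\exists a<2^\ell\ \exists\sigma\ \forall\tau\ \big[\,V(a,\sigma)=1 \wedge \big(a=2^\ell-1 \vee V(a+1,\tau)=0\big)\,\big]\ .
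\end{equation}
Suppose that $T$ proves this. Claim~\ref{witness} gives a Student for (\ref{ind}) whose total time and advice are bounded by the $e$-th power of the length of the input $(V,\sigma_0)$, for some constant $e$.

Put $\ell := \lceil (2ce+1)\log_2 r\rceil$. If $r$ is large and $V$ has size at most $(r\ell)^c$, then the input has length at most $r^{2c}$. So Student finishes in at most $r^{2ce} < 2^\ell-1$ rounds.

Call a candidate $(a,\sigma)$ \emph{valid} if $V(a,\sigma)=1$. Consider the Teacher who answers a valid candidate with $a<2^\ell-1$ by $\sigma_{a+1}$, and answers an invalid one by a string of zeros. For $a \ge 1$ let $G_a$ simulate this game until the first valid candidate of the form $(a,\sigma)$ appears, and output $\sigma$. If $\sigma_a$ is needed earlier, $G_a$ gives up. Let $G_0$ be trivial. These programs are $S$-bounded for some $S = r^{O(1)}$ with $S \ge r+2^\ell$. By the hypothesis of part 3 we can choose a large $r$ for which Claim~\ref{line} applies, and we play the game with the resulting $V$ and $\sigma_a$. By (i), all answers of Teacher are counter-examples.

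Number the rounds $j=0,1,\dots$. Suppose that in some round $j$ Student proposes a valid $(a,\sigma)$ with $a>j$, and take the first such round. Up to then he has received only strings among $\sigma_0,\dots,\sigma_j$ and strings of zeros. So $G_a$ carries the simulation through to round $j$ and outputs $\sigma$, contrary to (ii).

Hence every valid candidate has $a<2^\ell-1$, and Teacher refutes every candidate. This contradicts the choice of Student and completes the proof of the theorem.
\qed

\bigskip

\noindent
Two questions are not answered by this argument. One is whether part 1 holds for $T^1_2$; there the statement $(*)$ is witnessed only by a PLS problem \cite{BK94}, to which Claim~\ref{line} does not apply. The other is whether the average-case hypotheses in parts 2 and 3 can be replaced by worst-case ones, and in particular whether $S^1_2=T^1_2$ implies that the polynomial hierarchy collapses, as $\PV_1=S^1_2$ does \cite{KPT91}.

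\end{document}
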